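\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\db}{\bar\partial}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lev}{\mathcal{L}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Global regularity of a weighted Bergman projection\\ on every smooth pseudoconvex domain}
\author{Claude}
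\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study weighted Bergman projections on a bounded pseudoconvex domain of $\C^n$ with smooth boundary. Kohn obtained Sobolev estimates up to any prescribed finite order, with a weight that depends on this order. Here, we show that a single explicit weight, $(\log(1/|\rho|))^{-1-|z|^2}$ with $\rho$ a defining function, works for all orders and on all such domains. Its Bergman projection is bounded on every weighted Sobolev space of integer order and preserves smoothness up to the boundary. The logarithm can be replaced by functions tending to infinity arbitrarily slowly, but not by bounded ones. As an application, the holomorphic functions smooth up to the boundary always have a basis which is orthonormal for this weight. They form a space isomorphic to the space of rapidly decreasing sequences, in duality with the holomorphic functions of polynomial growth.
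\end{abstract}

\tableofcontents

\section{Introduction and main result}

\subsection{Description of the problem}

Let $n\geq2$ and let $\Omega\subset\C^n$ be a bounded pseudoconvex domain with $C^\infty$ boundary $b\Omega$. By a weight we mean a bounded, positive, continuous function $w$ on $\Omega$. The holomorphic functions in $L^2(\Omega,w\,dV)$ form a closed subspace $A^2(w)$, and the orthogonal projection
\[
P_w: L^2(\Omega,w\,dV)\to A^2(w)
\]
is the weighted Bergman projection. The domain is said to satisfy Condition~R if the unweighted projection preserves $C^\infty(\Ob)$. This property is a basic tool in the boundary theory of holomorphic functions and maps \cite{BL80,Be81}, but it fails on the worm domains \cite{Ch96}. We ask whether it can always be restored by a change of measure.

\subsection{Functional settings}

We denote by $\delta$ the distance to $b\Omega$. We fix any defining function $\rho\in C^\infty(\Ob)$, negative in $\Omega$ and scaled so that $|\rho|\leq e^{-2}$, and we set
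\[
\sigma:=\log(1/|\rho|)\geq 2 .
\]
Given a weight $w$, the scalar product and the norm of $L^2(\Omega,w\,dV)$ are written $(\cdot,\cdot)$ and $\|\cdot\|$. For $k\in\N=\{0,1,\dots\}$, the space $W^k(w)$ is defined by the norm
\[
\|f\|_k^2:=\sum_{|\gamma|\leq k}\int_\Omega|\partial^\gamma f|^2\,w\,dV ,
\]
where the sum runs over all real partial derivatives. The unweighted Sobolev spaces are written $W^k(\Omega)$.

We denote by $A^\infty(\Omega)$ the Fr\'echet space of holomorphic functions in $C^\infty(\Ob)$, and by $A^{-\infty}(\Omega)$ the space of holomorphic functions which are $O(\delta^{-N})$ for some $N$. Their discrete counterparts are the Fr\'echet space $\mathfrak s$ of sequences $(c_j)_{j\geq1}$ such that $\sup_j j^N|c_j|<\infty$ for every $N$, and its dual $\mathfrak s'$, made of the sequences of polynomial growth.

Finally, for a real function $u$ and $\xi\in\C^n$, we write
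\[
u_j:=\frac{\partial u}{\partial z_j},\qquad \partial u\cdot\xi:=\sum_j u_j\xi_j,\qquad
\Lev_u(\xi):=\sum_{j,l}\frac{\partial^2u}{\partial z_j\partial\bar z_l}\,\xi_j\bar\xi_l .
\]

\subsection{Main result}

We are interested in the following property.

\begin{defi}[Regularizing weight]
A weight $w$ on $\Omega$ is regularizing if $P_w$ is bounded on $W^k(w)$ for every $k\in\N$ and maps $C^\infty(\Ob)$ continuously into itself.
\end{defi}

By Kohn's theorem \cite{Ko73}, for each $k$ there is a number $t_k$ such that the projection associated with $e^{-t|z|^2}$ is bounded on $W^k(\Omega)$ when $t\geq t_k$. The threshold $t_k$ depends on $k$, so this does not give a regularizing weight. To our knowledge, no such weight was known on a general domain, or even on a worm domain. We have two aims:
\begin{itemize}
\item to give an explicit regularizing weight on every $\Omega$, and to measure how much it has to degenerate at the boundary;
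\item to deduce, on every $\Omega$, a description of $A^\infty(\Omega)$ and of its dual.
\end{itemize}
We replace Kohn's constant $t$ by a function of $\sigma$.

\begin{defi}[Profile]
\label{def:profile}
A profile is a positive nondecreasing function $\theta\in C^\infty([2,\infty))$ such that $\theta'$ is bounded, $|\theta^{(j)}|\leq C_j\theta'$ for every $j\geq 2$, and $\theta''=o(\theta')$ at infinity. With a profile $\theta$ and a number $a\geq0$, we associate the weight
\begin{equation}
\label{eq:weight}
w=e^{-\varphi},\qquad \varphi:=a\sigma+(1+|z|^2)\,\theta(\sigma).
\end{equation}
\end{defi}

For $a=0$, constant profiles give Kohn's weights up to a constant factor, and $\theta=\log$ gives
\[
w=\Big(\log\frac1{|\rho|}\Big)^{-1-|z|^2}.
\]
The main theorem is as follows.

\begin{thm}
\label{thm:main}
Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain with $C^\infty$ boundary, $\theta$ an unbounded profile and $a\geq0$. Then the weight \eqref{eq:weight} is regularizing. That is, for every $k\in\N$ there exists $C_k>0$ such that
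\[
\|P_wf\|_k\leq C_k\|f\|_k,\qquad \forall f\in W^k(w),
\]
and $P_w$ is a continuous projection of $C^\infty(\Ob)$ onto $A^\infty(\Omega)$.
\end{thm}

In particular, the weighted Bergman kernel $K_w(\cdot,\zeta)$ belongs to $A^\infty(\Omega)$ for every $\zeta\in\Omega$, since it is the projection of a test function. Moreover, if $v$ is a $\db$-closed $(0,1)$-form smooth on $\Ob$, the solution of $\db u=v$ with least norm in $L^2(\Omega,w\,dV)$ is smooth on $\Ob$. Indeed, it equals $u_0-P_wu_0$, where $u_0\in C^\infty(\Ob)$ is a solution given by \cite{Ko77}.

Theorem~\ref{thm:main} leads to the following structure theorem.

\begin{thm}
\label{thm:basis}
Under the assumptions of Theorem~\ref{thm:main}, there exists an orthonormal basis $(e_j)_{j\geq1}$ of $A^2(w)$ such that the map $(c_j)\mapsto\sum_jc_je_j$ is
\begin{enumerate}
\item an isomorphism of Fr\'echet spaces from $\mathfrak s$ onto $A^\infty(\Omega)$;
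\item a bijection from $\mathfrak s'$ onto $A^{-\infty}(\Omega)$, the series converging locally uniformly.
\end{enumerate}
Hence the scalar product of $A^2(w)$ extends to a pairing between $A^\infty(\Omega)$ and $A^{-\infty}(\Omega)$, and every continuous linear form on $A^\infty(\Omega)$ is given by exactly one element of $A^{-\infty}(\Omega)$.
\end{thm}

The assumption on the profile in Theorem~\ref{thm:main} cannot be dropped.

\begin{thm}
\label{thm:worm}
Let $\Omega$ be a worm domain, $\theta$ a bounded profile and $a=0$. Then, for every large enough $k$, the projection $P_w$ is not bounded on $W^k(w)$.
\end{thm}

Thus, for $a=0$, a profile gives a regularizing weight on all smooth bounded pseudoconvex domains if and only if it is unbounded.

\begin{rem}
Unbounded profiles may grow arbitrarily slowly. Take $R_1\geq1$, $R_{l+1}\geq2R_l$ and
\[
\theta(x)=\sum_{l\geq1}\big(1-e^{-x/R_l}\big).
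\]
Then $|\theta^{(j)}|\leq\theta'\leq2$ for $j\geq 1$, and $\limsup_{x\to\infty}|\theta''|/\theta'\leq1/R_l$ for each $l$. Hence $\theta$ is an unbounded profile. Since $\theta(x)\leq2+\#\{l:R_l\leq x\}$, it eventually lies below any given function tending to infinity, provided the $R_l$ grow fast enough.
\end{rem}

\begin{rem}
The estimates without loss hold in the weighted spaces. For $a=0$ and $\theta=\log$, one has $c_\eta\delta^{2\eta}\leq w\leq1$ for every $\eta>0$. By Hardy's inequality and the description of the Sobolev norms of harmonic functions in \cite[Theorem~4.1]{JK95}, $P_w$ then maps $W^k(\Omega)$ into $W^{k-\eta}(\Omega)$ for all $k\geq1$ and $0<\eta<1$. We do not claim the case $\eta=0$, and we do not treat the projections on forms of positive degree.
\end{rem}

The proofs are organized as follows.
\begin{itemize}
\item In Section~\ref{sec:basic}, we show that the Levi form of $\varphi$ tends to infinity at the boundary, which gives a compactness estimate. It also controls the normal component of a form, with a singular coefficient.
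\item In Section~\ref{sec:reg}, we prove Theorem~\ref{thm:main}. As the weight is not smooth on $\Ob$, the commutators of $\db^*$ with tangential vector fields have singular coefficients. We check that the worst ones act only on the normal component, so that Section~\ref{sec:basic} absorbs them.
\item In Section~\ref{sec:basis}, we obtain Theorem~\ref{thm:basis} by diagonalizing a Toeplitz operator. Section~\ref{sec:worm} contains the proof of Theorem~\ref{thm:worm}.
\end{itemize}

\subsection{Bibliography}

\paragraph{The unweighted projection.}
Global regularity follows from a compactness estimate, by the work of Kohn and Nirenberg \cite{KN65}, and Catlin \cite{Ca84} derived such estimates from bounded plurisubharmonic functions with large Levi form. Boas and Straube \cite{BS91} obtained regularity when there is a defining function which is plurisubharmonic on the boundary. In the opposite direction, after work of Kiselman \cite{Ki91}, Barrett \cite{Ba92} showed that Sobolev estimates of high order fail on the worm domains of Diederich and Forn{\ae}ss \cite{DF77}. Christ \cite{Ch96} then proved that Condition~R fails there. We refer to \cite{BS99} for a survey. Our absorption argument is that of \cite{KN65,Ko73}, the exhaustion by strictly pseudoconvex domains is used as in \cite{BS91}, and Section~\ref{sec:worm} is an adaptation of Barrett's scaling argument.

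\paragraph{Weighted projections.}
The closest earlier result is Kohn's theorem \cite{Ko73}. Smooth solutions of the $\db$-equation are deduced from it by a Mittag-Leffler argument involving infinitely many weights \cite{Ko77}. According to \cite[Section~3]{BS99}, Sibony made this construction linear, with an arbitrarily small loss of derivatives. These solutions are not obtained by minimizing a weighted $L^2$ norm. For weights vanishing at the boundary, estimates of all orders are known on domains of finite type \cite{BG95,CL97,CDM} and in rotation-invariant situations \cite{Ze11,CZ15}. On an unbounded model of the worm, Barrett, Ehsani and Peloso \cite{BEP15} built a projection which is regular on subspaces given by a Fourier decomposition. The fact that a Levi form tending to infinity gives compactness in weighted spaces appears, on $\C^n$, in \cite{HH07}. The fact that tangential derivatives of $f$ can control all derivatives of its projection was observed, for domains with a regular Bergman projection, by Herbig and McNeal \cite{HM12}.

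\paragraph{About duality.}
Bell \cite{Be82} proved that the unweighted pairing puts $A^\infty(\Omega)$ and $A^{-\infty}(\Omega)$ in duality when $\Omega$ is strictly pseudoconvex. On a pseudoconvex domain, this duality is equivalent to Condition~R \cite{BB84,Kom84}, so it fails on the worm. Theorem~\ref{thm:basis} shows that a logarithmic change of measure always restores it. Lemma~\ref{lem:bell} below is a weighted form of Bell's integration by parts \cite{Be81}.

\section{Basic estimates for the weighted $\db$-Neumann problem}
\label{sec:basic}

This section collects the first order estimates, the main ones being Propositions~\ref{prop:basic} and~\ref{prop:compact}. Until the end of Section~\ref{sec:basis}, $\theta$ is an unbounded profile and $w=e^{-\varphi}$ is given by \eqref{eq:weight}. We view $\theta,\theta',\theta''$ as functions on $\Omega$, by evaluating them at $\sigma(z)$, and we set
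\[
\lambda:=1+|z|^2,\qquad \kappa:=a+\lambda\theta'.
\]
The function $\kappa$ is bounded, $\kappa\geq\theta'\geq 0$, and $\theta(2)\leq\theta\leq C\sigma$.

\subsection{The Levi form of the weight}

\begin{prop}
\label{prop:levi}
There exist $c_0,C>0$ such that, with $r:=\rho\,e^{-c_0|z|^2}$, the function $-\log|r|$ is strictly plurisubharmonic on $\Omega$ and
\begin{equation}
\label{eq:levi}
\Lev_\varphi(\xi)\geq(\theta-C)|\xi|^2+\frac\kappa8\,\frac{|\partial r\cdot\xi|^2}{r^2}\qquad\text{on }\Omega,\quad\forall\xi\in\C^n .
\end{equation}
\end{prop}

\begin{proof}
\textit{Step 1: The function $\sigma$.} We argue as in \cite{Ra81}. By pseudoconvexity, one has $\Lev_\rho(\xi)\geq-C|\xi||\partial\rho\cdot\xi|$ on $b\Omega$. Every $z\in\Omega$ is within $C|\rho(z)|$ of the boundary, so
\[
\Lev_\rho(\xi)\geq-C|\rho||\xi|^2-C|\xi||\partial\rho\cdot\xi|\qquad\text{on }\Omega .
\]
Since $\partial\sigma=\partial\rho/|\rho|$ and $\Lev_\sigma(\xi)=\Lev_\rho(\xi)/|\rho|+|\partial\sigma\cdot\xi|^2$, we get, for some $C_1$,
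\begin{equation}
\label{eq:sigma}
\Lev_\sigma(\xi)\geq\tfrac12|\partial\sigma\cdot\xi|^2-C_1|\xi|^2 .
\end{equation}
With $c_0:=C_1+1$, the function $-\log|r|=\sigma+c_0|z|^2$ is strictly plurisubharmonic.

\step{Step 2: The function $\varphi$.} A direct computation gives
\[
\Lev_\varphi(\xi)=\theta|\xi|^2+\kappa\Lev_\sigma(\xi)+\lambda\theta''|\partial\sigma\cdot\xi|^2+2\theta'\re\big((\partial\sigma\cdot\xi)\,\overline{\partial\lambda\cdot\xi}\,\big).
\]
The last term is at most $\frac\kappa8|\partial\sigma\cdot\xi|^2+C|\xi|^2$ in modulus. The same bound holds for the third term, because $\lambda|\theta''|\leq\theta'/8$ outside a compact subset of $\Omega$. With \eqref{eq:sigma}, this yields
\[
\Lev_\varphi(\xi)\geq(\theta-C)|\xi|^2+\tfrac\kappa4|\partial\sigma\cdot\xi|^2 .
\]
As $\sigma_j=r_j/|r|-c_0\bar z_j$, estimate \eqref{eq:levi} follows.
\end{proof}

\subsection{Behaviour of the weight near the boundary}

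Fix $s_0\in(0,\frac1{2e})$ so small that $\partial r\neq0$ on the collar $U:=\{z\in\Ob:|r|\leq2s_0\}$. On $U$, define
\[
\bar L:=\frac1{|\partial r|^2}\sum_jr_j\frac\partial{\partial\bar z_j},\qquad\text{where }|\partial r|^2:=\sum_j|r_j|^2 .
\]
Then $\bar Lr=1$. The flow of $-\re\bar L$ gives coordinates $(s,y)\in[0,2s_0]\times b\Omega$ on $U$ in which
\begin{equation}
\label{eq:collar}
s=|r|,\qquad\bar L=-\partial_s+iT,\qquad dV=J(s,y)\,ds\,dy .
\end{equation}
Here $T$ is a real vector field with $Tr=0$, $dy$ is the surface measure, and $J$ is smooth and positive. Derivatives $\partial_y^\gamma$ are taken in a fixed finite atlas of $b\Omega$.

Let $\chi_0=\chi_0(s)$ be smooth, equal to $1$ on $[0,s_0]$ and supported in $[0,2s_0)$. We denote by $X_1,\dots,X_d$ the real vector fields
\[
\chi_0\Big(\frac{\partial r}{\partial x_p}\frac\partial{\partial x_q}-\frac{\partial r}{\partial x_q}\frac\partial{\partial x_p}\Big),\qquad1\leq p<q\leq2n,
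\]
where $x_1,\dots,x_{2n}$ are the real coordinates. They satisfy $X_ir=0$. On $\{s\leq s_0\}$, every smooth vector field is a combination of the $X_i$ and $\bar L$, with coefficients smooth up to $b\Omega$. For a word $I=(i_1,\dots,i_l)$, we set $|I|:=l$ and $X^I:=X_{i_1}\cdots X_{i_l}$. The tangential norms are
\[
[f]_k^2:=\sum_{|I|\leq k}\|X^If\|^2 .
\]

\begin{lem}
\label{lem:weight}
The following properties hold.
\begin{enumerate}
\item One has $\varphi_j=\kappa\,r_j/|r|+b_j$, where $|X^I\kappa|\leq C_I\kappa$ and $|X^Ib_j|\leq C_I\theta$ for every $I$.
\item In the collar, $\theta\leq C\log(1/s)$ and $|\partial_y^\gamma\varphi|\leq C_\gamma\log(1/s)$ for $|\gamma|\geq1$. Moreover,
\begin{equation}
\label{eq:monotone}
w(s,y)\leq Cw(s',y)\qquad\text{for }0<s\leq s'\leq2s_0 .
\end{equation}
\item There exist $c,M>0$ such that $c\,\delta^M\leq w\leq1$. The values of $w$ on a ball $B(z,\delta(z)/2)$ are comparable, uniformly in $z$.
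\end{enumerate}
\end{lem}

\begin{proof}
We have $\varphi_j=\kappa\sigma_j+\theta\bar z_j$, which gives the first formula with $b_j=(\theta-c_0\kappa)\bar z_j$. Since $\sigma=-\log|r|-c_0|z|^2$, the tangential derivatives of $\sigma$ of positive order are bounded. By the chain rule and Definition~\ref{def:profile}, those of $\theta$ and $\theta'$ are $O(\theta')$. This proves the first item and the bound on $\partial_y^\gamma\varphi$. Next,
\[
\partial_s\varphi=\kappa\big(-1/s+O(1)\big)+\theta\,\partial_s\lambda\leq C\log(1/s).
\]
The right-hand side is integrable, so $\varphi(s',y)-\varphi(s,y)\leq C$ for $s\leq s'$. This is \eqref{eq:monotone}. The last item follows from $0\leq\varphi\leq C\sigma$ and $|\nabla\varphi|\leq C/\delta$.
\end{proof}

\begin{lem}
\label{lem:holo}
There exists $m_0\in\N$ such that, for all $k,m\in\N$ and all holomorphic functions $h$ on $\Omega$,
\begin{align}
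\label{eq:embed}
\|h\|_{C^k(\Ob)}&\leq C_k\|h\|_{k+m_0},\\
\label{eq:gain}
\||\rho|^mh\|_{k+m}&\leq C_{k,m}\|h\|_k .
\end{align}
\end{lem}

\begin{proof}
The mean value inequality and Lemma~\ref{lem:weight} give $|\partial^\gamma h|\leq C\delta^{-n-M/2}\|h\|_{|\gamma|}$. Integrating a fixed number of times along the inner normals, we get \eqref{eq:embed}. Cauchy's estimates on the balls $B(z,\delta(z)/2)$ give $\|\delta^{|\gamma|}\partial^\gamma g\|\leq C_\gamma\|g\|$ for holomorphic $g$. Applied to the derivatives of $h$ of order at most $k$, together with Leibniz's formula, this proves \eqref{eq:gain}.
\end{proof}

\subsection{Uniform estimates on interior domains}
\label{sec:interior}

For $0<\eps<s_0/4$, let $\Omega_\eps:=\{z\in\Omega:r<-\eps\}$. By Proposition~\ref{prop:levi}, this is a strictly pseudoconvex domain with smooth boundary, and $\varphi$ is smooth on $\Ob_\eps$. In this subsection, \emph{norms are taken on $\Omega_\eps$ and constants do not depend on $\eps$.} We write $|\bar\nabla u|^2:=\sum_j|\partial u/\partial\bar z_j|^2$.

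\begin{lem}
\label{lem:elliptic}
For every $u\in C^\infty(\Ob_\eps)$,
\begin{equation}
\label{eq:elliptic}
\|\theta u\|+\|u\|_1\leq C\big([u]_1+\|\bar\nabla u\|\big).
\end{equation}
If $h\in C^\infty(\Ob_\eps)$ is holomorphic, then, for every $k\in\N$,
\begin{equation}
\label{eq:tangential}
\|h\|_k\leq C_k[h]_k .
\end{equation}
\end{lem}

\begin{proof}
On $\{s\leq s_0\}$, the first derivatives of $u$ are combinations of $X_iu$ and $\bar Lu$. On the rest of $\Omega_\eps$, we use a fixed cutoff function $\chi$ and the identity
\begin{equation}
\label{eq:interior}
\|\nabla(\chi u)\|_{L^2(\C^n)}=2\|\bar\nabla(\chi u)\|_{L^2(\C^n)} .
\end{equation}
This gives the bound on $\|u\|_1$. For $\eps\leq s\leq s_0$, the one-dimensional Sobolev inequality on $[s,2s_0]$ and \eqref{eq:monotone} give
\[
(\theta^2|u|^2w)(s,y)\leq C\log^2(1/s)\int_s^{2s_0}\big((|u|^2+|\partial_su|^2)\,w\big)(s',y)\,ds'.
\]
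Integrating in $(s,y)$, we obtain $\|\theta u\|\leq C\|u\|_1$, and \eqref{eq:elliptic} is proved.

If $h$ is holomorphic, so are its partial derivatives, and $\bar L$ annihilates them. By induction on $|\gamma|$, on $\{s\leq s_0\}$, the function $\partial^\gamma h$ is a combination of the $X^Ih$, $|I|\leq|\gamma|$, with coefficients smooth up to $b\Omega$. On the remaining compact set, we use Cauchy's estimates.
\end{proof}

For a $(0,1)$-form $\beta=\sum_j\beta_j\,d\bar z_j$, we set $\nu\beta:=\sum_jr_j\beta_j$. We call $\beta$ \emph{admissible} if it is smooth on $\Ob_\eps$ and $\nu\beta=0$ on $b\Omega_\eps$. Such a form is in the domain of the adjoint $\db^*$ of $\db$ for the weight $w$. By Lemma~\ref{lem:weight},
\begin{equation}
\label{eq:adjoint}
\db^*\beta=-\sum_j\frac{\partial\beta_j}{\partial z_j}+\kappa\,\frac{\nu\beta}{|r|}+\sum_jb_j\beta_j .
\end{equation}
We put $Q(\beta):=(\|\db\beta\|^2+\|\db^*\beta\|^2)^{1/2}$. We need three classical facts.
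\begin{itemize}
\item[(F1)] The Morrey--Kohn--H\"ormander inequality \cite{Ho65}: for admissible $\beta$,
\[
Q(\beta)^2\geq\|\bar\nabla\beta\|^2+\int_{\Omega_\eps}\Lev_\varphi(\beta)\,w\,dV .
\]
\item[(F2)] H\"ormander's theorem \cite{Ho65}: let $\psi\in C^2(\Ob_\eps)$ satisfy $\Lev_\psi(\xi)\geq|\xi|^2$, and let $q\geq1$. Every square integrable $\db$-closed $(0,q)$-form $v$ on $\Omega_\eps$ can be written $v=\db u$, with $\int|u|^2e^{-\psi}\leq\int|v|^2e^{-\psi}$.
\item[(F3)] Kohn's regularity theorem on strictly pseudoconvex domains \cite{KN65,FK72}: let $P^\eps$ be the Bergman projection of $L^2(\Omega_\eps,w\,dV)$. For $f\in C^\infty(\Ob_\eps)$, there is an admissible form $\alpha$ such that
\[
\db\alpha=0,\qquad\db^*\alpha=f-P^\eps f .
\]
In particular, $P^\eps f\in C^\infty(\Ob_\eps)$.
\end{itemize}
In (F3), $\alpha$ is the image of $\db f$ under the weighted $\db$-Neumann operator. A weight smooth and positive on $\Ob_\eps$ changes $\db^*$ only by a term of order zero, so it does not affect the subelliptic estimate. We use (F3) only qualitatively.

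\begin{prop}
\label{prop:basic}
For every admissible form $\beta$,
\[
\|\bar\nabla\beta\|+\|\theta^{1/2}\beta\|+\|\kappa^{1/2}\,\nu\beta/r\|\leq C\,Q(\beta).
\]
\end{prop}

\begin{proof}
By (F1) and \eqref{eq:levi}, it is enough to show that $\|\beta\|\leq CQ(\beta)$. By \eqref{eq:levi} again, (F2) applies to $\psi=\varphi+C|z|^2$ for a large constant $C$. The weights $e^{-\psi}$ and $w$ are comparable, so every closed form $v$ of positive degree can be written $\db u$ with $\|u\|\leq C\|v\|$.

Write $\beta=\beta'+\beta''$, with $\beta'\in\ker\db$ and $\beta''\perp\ker\db$. The form $\beta''$ is the solution of least norm of $\db u=\db\beta$, so $\|\beta''\|\leq C\|\db\beta\|$. Moreover, $\beta'=\db u$ with $\|u\|\leq C\|\beta'\|$, so
\[
\|\beta'\|^2=(\beta,\db u)=(\db^*\beta,u)\leq C\|\db^*\beta\|\,\|\beta'\| .\qedhere
\]
\end{proof}

We let the fields $X_i$ act on $(0,1)$-forms through the operators
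\[
(D_i\beta)_l:=X_i\beta_l+\frac{\overline{r_l}}{|\partial r|^2}\sum_j(X_ir_j)\beta_j ,
\]
whose coefficients are smooth on $\Ob$. They are chosen so that
\begin{equation}
\label{eq:normal}
\nu D_i\beta=X_i(\nu\beta).
\end{equation}
As $X_i$ is tangent to $b\Omega_\eps$, the operator $D_i$ preserves admissibility. We write $D^I:=D_{i_1}\cdots D_{i_l}$. The next statement is the only place in the proof of Theorem~\ref{thm:main} where the unboundedness of $\theta$ is used.

\begin{prop}
\label{prop:compact}
For every $\eta>0$, there exist $C_\eta,\eps_\eta>0$ such that, for all $\eps<\eps_\eta$, all admissible $\beta$ and all $i$,
\[
\|D_i\beta\|\leq\eta\,Q(D_i\beta)+C_\eta\|\beta\| .
\]
\end{prop}

\begin{proof}
The set $\{\theta\leq\eta^{-2}\}$ is a compact subset of $\Omega$. Choose a real function $\chi\in C_c^\infty(\Omega)$ equal to $1$ on it, and take $\eps$ so small that $\Omega_\eps$ contains the support of $\chi$. Set $\tilde\beta:=D_i\beta$. Since $1\leq\eta^2\theta+\chi^2$, an integration by parts gives
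\[
\|\tilde\beta\|^2\leq\eta^2\|\theta^{1/2}\tilde\beta\|^2+(\chi^2D_i\beta,\tilde\beta)
\leq\eta^2\|\theta^{1/2}\tilde\beta\|^2+C_\eta\|\beta\|\,\|\chi\tilde\beta\|_1 .
\]
By \eqref{eq:interior} and Proposition~\ref{prop:basic}, $\|\chi\tilde\beta\|_1\leq C_\eta Q(\tilde\beta)$. Therefore
\[
\|\tilde\beta\|^2\leq C\eta^2Q(\tilde\beta)^2+C_\eta\|\beta\|\,Q(\tilde\beta),
\]
with $C$ independent of $\eta$. We conclude by Young's inequality, after renaming $\eta$.
\end{proof}

\section{Regularity of the projection with simultaneous estimates}
\label{sec:reg}

We now prove Theorem~\ref{thm:main}. We establish the following stronger statement, in which only tangential derivatives of $f$ are involved. This form is needed in Section~\ref{sec:basis}.

\begin{thm}
\label{thm:tangential}
For every $k\in\N$, there exists $C_k>0$ such that, for every $f\in C^\infty(\Omega)$ with $[f]_k<\infty$,
\[
\|P_wf\|_k\leq C_k[f]_k .
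\]
\end{thm}

In Subsections~\ref{sec:comm} and~\ref{sec:apriori}, we keep the conventions of Subsection~\ref{sec:interior}.

\subsection{Structure of the commutators}
\label{sec:comm}

Let $\mathcal R$ be the set of operators, from $(0,1)$-forms to functions on $\Omega$, of the form
\begin{equation}
\label{eq:class}
R\beta=R_1\beta+p\,\frac{\nu\beta}{|r|}+\sum_jq_j\beta_j .
\end{equation}
Here $R_1$ is a differential operator of order at most one with coefficients in $C^\infty(\Ob)$, and $p,q_j\in C^\infty(\Omega)$ satisfy
\[
|X^Ip|\leq C_I\kappa,\qquad|X^Iq_j|\leq C_I\theta,\qquad\text{for every }I .
\]
The components of $\db$ belong to $\mathcal R$. So does $\db^*$, by \eqref{eq:adjoint} and Lemma~\ref{lem:weight}.

\begin{lem}
\label{lem:comm}
Let $R\in\mathcal R$ and let $I$ be a word. There exist operators $R_{I,I'}\in\mathcal R$ such that
\begin{equation}
\label{eq:comm}
X^IR=RD^I+\sum_{|I'|<|I|}R_{I,I'}D^{I'} .
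\end{equation}
Moreover, for every admissible form $\beta$,
\begin{equation}
\label{eq:Rbound}
\|R\beta\|\leq C_R\Big(\sum_i\|D_i\beta\|+Q(\beta)\Big).
\end{equation}
\end{lem}

\begin{proof}
For \eqref{eq:comm}, by induction, it suffices to check that $X_iR-RD_i\in\mathcal R$. Write $D_i=X_i+A_i$, where $A_i$ is a matrix with entries in $C^\infty(\Ob)$. Using $X_ir=0$ and \eqref{eq:normal}, we find
\[
(X_iR-RD_i)\beta=\big([X_i,R_1]-R_1A_i\big)\beta+(X_ip)\frac{\nu\beta}{|r|}+\sum_j\big((X_iq_j)\beta_j-q_j(A_i\beta)_j\big),
\]
which is again of the form \eqref{eq:class}. Since $\kappa$ is bounded,
\[
\|R\beta\|\leq C\big(\|\beta\|_1+\|\kappa^{1/2}\nu\beta/r\|+\|\theta\beta\|\big).
\]
Estimate \eqref{eq:Rbound} now follows from \eqref{eq:elliptic}, applied to each component of $\beta$, and from Proposition~\ref{prop:basic}.
\end{proof}

\subsection{A priori estimates on the interior domains}
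\label{sec:apriori}

\begin{prop}
\label{prop:apriori}
For every $k\in\N$, there exist $C_k,\eps_k>0$ such that, for all $\eps<\eps_k$ and all $f\in C^\infty(\Ob_\eps)$,
\[
\|P^\eps f\|_k\leq C_k[f]_k .
\]
\end{prop}

\begin{proof}
Let $h:=P^\eps f$ and let $\alpha$ be given by (F3). We set
\[
E_k:=\sum_{|I|\leq k}Q(D^I\alpha),\qquad G_k:=\sum_{|I|\leq k}\|D^I\alpha\| .
\]
These quantities are finite by (F3). In view of \eqref{eq:tangential}, it is enough to prove by induction on $k$ that, for $\eps$ small,
\begin{equation}
\label{eq:induction}
E_k+[h]_k\leq C_k[f]_k .
\end{equation}
For $k=0$, this holds because $E_0=\|f-h\|\leq\|f\|$ and $\|h\|\leq\|f\|$.

Let $k\geq1$ and $|I|\leq k$. We apply $X^I$ to the equations of (F3) and use Lemma~\ref{lem:comm}. This gives
\begin{equation}
\label{eq:commuted}
\|\db D^I\alpha\|+\|\db^*D^I\alpha-X^I(f-h)\|\leq C(G_k+E_{k-1}).
\end{equation}

\step{Step 1: Estimate of the form $\alpha$.} From \eqref{eq:commuted}, we get at once
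\begin{equation}
\label{eq:step1}
E_k\leq C\big([f]_k+[h]_k+G_k+E_{k-1}\big).
\end{equation}

\step{Step 2: Estimate of the projection $h$.} By \eqref{eq:commuted},
\[
X^Ih=X^If-\db^*D^I\alpha+g_I,\qquad\|g_I\|\leq C(G_k+E_{k-1}).
\]
We take the scalar product with $X^Ih$. The form $D^I\alpha$ is admissible and $h$ is holomorphic, so
\[
(\db^*D^I\alpha,X^Ih)=(D^I\alpha,\db X^Ih)=(D^I\alpha,[\db,X^I]h).
\]
The commutator $[\db,X^I]$ has order at most $k$ and coefficients in $C^\infty(\Ob)$. By \eqref{eq:tangential}, the last scalar product is thus bounded by $CG_k[h]_k$. Summing over $I$ and dividing by $[h]_k$, we obtain
\begin{equation}
\label{eq:step2}
[h]_k\leq C\big([f]_k+G_k+E_{k-1}\big).
\end{equation}

\step{Step 3: Absorption.} By Propositions~\ref{prop:compact} and~\ref{prop:basic}, for every $\eta>0$ and $\eps<\eps_\eta$,
\[
G_k\leq\eta E_k+C_{\eta,k}E_{k-1}.
\]
Together with \eqref{eq:step1} and \eqref{eq:step2}, this gives
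\[
E_k+[h]_k\leq C\big([f]_k+\eta E_k+(1+C_{\eta,k})E_{k-1}\big),
\]
where $C$ depends on $k$ but not on $\eta$ or $\eps$. We choose $\eta=1/(2C)$ and use the induction hypothesis to get \eqref{eq:induction}.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:tangential} and~\ref{thm:main}}

\textit{Step 1: Passing to the limit.} Let $f\in C^\infty(\Omega)$ with $[f]_k<\infty$, and let $h_\eps$ be the function $P^\eps f$ extended by zero to $\Omega$. Since $\|h_\eps\|\leq\|f\|$, along a sequence $\eps\to0$ the functions $h_\eps$ converge to some $h\in A^2(w)$, weakly in $L^2(\Omega,w\,dV)$ and locally uniformly with all their derivatives. For $g\in A^2(w)$, we have
\[
\int_{\Omega_\eps}(f-h_\eps)\,\bar g\,w\,dV=0 .
\]
In the limit, $(f-h,g)=0$, so $h=P_wf$. Proposition~\ref{prop:apriori} and Fatou's lemma then give Theorem~\ref{thm:tangential}.

\step{Step 2: Conclusion.} We have $[f]_k\leq C\|f\|_k$. The weight is locally bounded above and below, so the Meyers--Serrin argument shows that $C^\infty(\Omega)\cap W^k(w)$ is dense in $W^k(w)$. Hence $P_w$ is bounded on $W^k(w)$. Finally, $w\leq1$ and \eqref{eq:embed} give
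\[
\|P_wf\|_{C^k(\Ob)}\leq C\|f\|_{C^{k+m_0}(\Ob)} .
\]
As $P_w$ is the identity on $A^\infty(\Omega)$, Theorem~\ref{thm:main} is proved. \qed

\section{An orthonormal basis of $A^\infty(\Omega)$ and duality}
\label{sec:basis}

In this section we prove Theorem~\ref{thm:basis}, by using Theorem~\ref{thm:tangential} for several values of the parameter $a$. For $b\geq0$, let $w_b$ be the weight \eqref{eq:weight} with $a$ replaced by $b$. We denote by $(\cdot,\cdot)_{(b)}$ and $\|\cdot\|_{(b)}$ the corresponding scalar product and norm. Symbols without this index still refer to $w=w_a$. We have
\[
w_{a+m}=|\rho|^mw,\qquad A^{-\infty}(\Omega)=\bigcup_{m\in\N}A^2(w_{a+m}),
\]
the second equality being a consequence of the mean value inequality. The space $P_{w_b}(C_c^\infty(\Omega))$ is dense in $A^2(w_b)$. So, by Theorem~\ref{thm:main},
\begin{equation}
\label{eq:dense}
A^\infty(\Omega)\text{ is dense in }A^2(w_b)\text{ for every }b\geq0 .
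\end{equation}

\subsection{Invertibility of Toeplitz operators}

\begin{lem}
\label{lem:bell}
Let $b\geq0$ and $f\in A^\infty(\Omega)$. There exists $f_1\in A^\infty(\Omega)$ such that
\[
(f,g)_{(b)}=(f_1,g)_{(b+1)},\qquad\forall g\in A^\infty(\Omega).
\]
\end{lem}

\begin{proof}
In the coordinates \eqref{eq:collar}, set
\[
Z:=w_bJ,\qquad F(s,y):=\int_0^s(fZ)(s',y)\,ds' .
\]
If $g\in A^\infty(\Omega)$, then $\bar Lg=0$, that is, $\partial_s\bar g=-iT\bar g$. Integrating by parts in $s$ and then in $y$, we find
\[
\int_\Omega\chi_0f\bar g\,w_b\,dV=\iint\chi_0\,(\partial_sF)\,\bar g\,ds\,dy=\iint\big(-\chi_0'F+i\chi_0\,{}^tTF\big)\,\bar g\,ds\,dy ,
\]
where ${}^tT$ is the transpose of $T$ for the measure $dy$. Hence $(f,g)_{(b)}=(u,g)_{(b+1)}$, with
\[
u:=\frac1{|\rho|}\Big((1-\chi_0)f+\frac{-\chi_0'F+i\chi_0\,{}^tTF}{Z}\Big)\in C^\infty(\Omega).
\]
By the second item of Lemma~\ref{lem:weight},
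\[
|\partial_y^\gamma Z^{\pm1}|\leq C\log^{|\gamma|}(1/s)\,Z^{\pm1},\qquad
|\partial_y^\gamma F|\leq C\,s\log^{|\gamma|}(1/s)\,Z .
\]
Since $|\rho|=s\,e^{c_0|z|^2}$, it follows that $|X^Iu|\leq C_I\log^{|I|+1}(1/s)$ near the boundary. All the tangential norms of $u$ are therefore finite. By Theorem~\ref{thm:tangential} and \eqref{eq:embed}, both for the weight $w_{b+1}$, the function $f_1:=P_{w_{b+1}}u$ belongs to $A^\infty(\Omega)$. It has the required property.
\end{proof}

For $m\in\N$, we define the Toeplitz operator $S_mf:=P_w(|\rho|^mf)$ on $A^2(w)$. It satisfies
\[
(S_mf,g)=(f,g)_{(a+m)},\qquad\forall f,g\in A^2(w),
\]
so it is self-adjoint, positive and injective.

\begin{prop}
\label{prop:toeplitz}
For every $m\in\N$, the operator $S_m$ is an automorphism of the Fr\'echet space $A^\infty(\Omega)$. Moreover, for every $k\in\N$ and every holomorphic $f\in W^k(w)$,
\begin{equation}
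\label{eq:smoothing}
\|S_mf\|_{k+m}\leq C\|f\|_k .
\end{equation}
\end{prop}

\begin{proof}
Estimate \eqref{eq:smoothing} follows from \eqref{eq:gain} and Theorem~\ref{thm:main}. In particular, $S_m$ is continuous on $A^\infty(\Omega)$. Let $f\in A^\infty(\Omega)$. Applying Lemma~\ref{lem:bell} $m$ times, we find $f_m\in A^\infty(\Omega)$ such that $(f,g)=(f_m,g)_{(a+m)}$ for all $g\in A^\infty(\Omega)$. By \eqref{eq:dense}, this means that $S_mf_m=f$. The open mapping theorem ends the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:basis}}

\textit{Step 1: The spectrum of $S:=S_1$.} By \eqref{eq:smoothing} and \eqref{eq:embed}, the power $S^{m_0}$ is bounded from $A^2(w)$ to $C(\Ob)$. It is therefore a Hilbert--Schmidt operator on $A^2(w)$. Thus $S$ has an orthonormal basis of eigenfunctions $(e_j)_{j\geq1}$, with eigenvalues $\tau_1\geq\tau_2\geq\dots>0$ such that $\sum_j\tau_j^{2m_0}<\infty$. We claim that, for some $N_0>0$,
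\begin{equation}
\label{eq:eigen}
C^{-1}j^{-N_0}\leq\tau_j\leq Cj^{-1/(2m_0)} .
\end{equation}
The upper bound is clear. For the lower bound, let $j\geq2$ and let $p$ be a polynomial in $z_1$ of degree less than $j$. There is $R>0$ such that $\Ob$ is a union of closed balls $\overline B(z_0,R)$. Bernstein's inequality on the complex lines through $z_0$ gives
\[
\sup_{B(z_0,R)}|p|\leq(1-1/j)^{-j}\sup_{B(z_0,R-R/j)}|p|\leq4\sup_{\{\delta\geq R/j\}}|p| .
\]
By the mean value inequality and the lower bound $w\geq c\delta^M$, we deduce
\[
\|p\|^2\leq C\sup_\Omega|p|^2\leq Cj^{2n+M+1}\|p\|^2_{(a+1)}=Cj^{2n+M+1}(Sp,p).
\]
These polynomials form a space of dimension $j$, so the min-max principle gives \eqref{eq:eigen}.

\step{Step 2: The space $A^\infty(\Omega)$.} We have
\[
A^\infty(\Omega)=\bigcap_{m\in\N}S^m\big(A^2(w)\big).
\]
One inclusion comes from the surjectivity of $S$ on $A^\infty(\Omega)$, and the other one from \eqref{eq:smoothing} and \eqref{eq:embed}. So a function $f\in A^2(w)$ belongs to $A^\infty(\Omega)$ if and only if $\sum_j\tau_j^{-2m}|(f,e_j)|^2<\infty$ for all $m$. By \eqref{eq:eigen}, this means that $((f,e_j))_j\in\mathfrak s$. The map $(c_j)\mapsto\sum_jc_je_j$ is thus a bijection from $\mathfrak s$ onto $A^\infty(\Omega)$. It is continuous by \eqref{eq:smoothing}, hence it is an isomorphism. This proves the first item.

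\step{Step 3: From $\mathfrak s'$ to $A^{-\infty}(\Omega)$.} By Step~2, for every $N$ there exists $m$ such that $|(f,e_j)|\leq Cj^{-N}\|f\|_m$ for all $f\in A^\infty(\Omega)$ and all $j$. Taking $f=S_me_j$ and using \eqref{eq:smoothing}, we get
\begin{equation}
\label{eq:synthesis}
\|e_j\|_{(a+m)}^2=(S_me_j,e_j)\leq Cj^{-N}.
\end{equation}
Consequently, if $(c_j)\in\mathfrak s'$, the series $\sum_jc_je_j$ converges absolutely in $A^2(w_{a+m})$ for $m$ large. In particular, it converges locally uniformly to an element of $A^{-\infty}(\Omega)$.

\step{Step 4: From $A^{-\infty}(\Omega)$ to $\mathfrak s'$.} For $g\in A^2(w_{a+m})$, set
\[
c_j(g):=(g,S_m^{-1}e_j)_{(a+m)} .
\]
If $g\in A^\infty(\Omega)$, this is just $(g,e_j)$. By \eqref{eq:dense}, the definition therefore does not depend on $m$. By Step~2, each seminorm of $e_j$ in $A^\infty(\Omega)$ grows at most polynomially in $j$. Since $S_m^{-1}$ is continuous, there exists $N=N(m)$ such that
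\begin{equation}
\label{eq:analysis}
|c_j(g)|\leq Cj^N\|g\|_{(a+m)} .
\end{equation}
The functionals $c_j$ are continuous on each $A^2(w_{a+m})$ and biorthogonal to $(e_j)$, so the map of Step~3 is injective. By \eqref{eq:synthesis} and \eqref{eq:analysis}, the map $g\mapsto\sum_jc_j(g)e_j$ is continuous from $A^2(w_{a+m})$ to $A^2(w_{a+m'})$ for $m'$ large. It is the identity on the dense subspace $A^\infty(\Omega)$, hence on all of $A^2(w_{a+m})$. This proves the second item.

The last assertion of the theorem is then the duality between $\mathfrak s$ and $\mathfrak s'$, the pairing being $\sum_j(f,e_j)\overline{c_j(g)}$. \qed

\section{Bounded profiles on the worm domain}
\label{sec:worm}

It remains to prove Theorem~\ref{thm:worm}. We follow the method of \cite{Ba92}, keeping track of the weight. Let $\mu>0$ and let $\phi:\R\to[0,\infty)$ be a smooth, even, convex function which vanishes exactly on $[-\mu,\mu]$. With $t:=\log|z_2|^2$, the worm domain is
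\[
\W:=\big\{z\in\C^2:\ z_2\neq0,\ |z_1-e^{it}|^2<1-\phi(t)\big\}.
\]
It is bounded and pseudoconvex, and its boundary is smooth and contains the annulus $\{z_1=0,\ |t|\leq\mu\}$.

If $\theta$ is bounded and $a=0$, the weight \eqref{eq:weight} extends to a positive continuous function on $\overline\W$, equal to $\exp(-\theta(\infty)(1+|z|^2))$ on the boundary. Then $W^k(w)=W^k(\W)$, and Theorem~\ref{thm:worm} is a special case of the following statement.

\begin{prop}
Let $w$ be positive and continuous on $\overline\W$. Assume that $w(0,z_2)=\omega(t)$ depends only on $t$ for $|t|\leq\mu$. Then $P_w$ is not bounded on $W^k(\W)$ for any large enough $k$.
\end{prop}

\begin{proof}
The function $\hat\omega(u):=\int_{-\mu}^\mu e^{ut}\omega(t)\,dt$ is entire, of exponential type. It is positive on $\R$ and tends to $+\infty$ at both ends of $\R$, so it is not of the form $Ce^{cu}$. By Hadamard's theorem and conjugation, it has a zero $u_0$ with $\im u_0>0$. Choose $q\in\{0,1\}$ such that
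\[
\xi_0:=(q+1-u_0)/2
\]
has a nonzero real part. We assume that $P_w$ is bounded on $W^k(\W)$ for some $k>|\im\xi_0|$, and we look for a contradiction.

\step{Step 1: Scaling.} Set $V_\mu:=\{\re(z_1e^{-it})>0,\ |t|<\mu\}$. For $\Lambda\geq1$, the image of $\W$ under $z\mapsto(\Lambda z_1,z_2)$ is
\[
\W_\Lambda=\big\{|z_1|^2/\Lambda+\Lambda\phi(t)<2\re(z_1e^{-it})\big\}.
\]
These domains lie in a fixed $V_{\mu'}$. For $\Lambda$ large they contain any given compact subset of $V_\mu$, and their indicator functions converge almost everywhere to that of $V_\mu$.

Let $f\in C_c^\infty(V_\mu)$. For $\Lambda$ large, let $h_\Lambda$ be its Bergman projection on $\W_\Lambda$ for the weight $w_\Lambda(z):=w(z_1/\Lambda,z_2)$. The function $h_\Lambda(\Lambda z_1,z_2)$ is the image under $P_w$ of $f(\Lambda z_1,z_2)$, whose norm in $W^k(\W)$ is $O(\Lambda^{k-1})$. Therefore
\[
\|h_\Lambda\|_{L^2(\W_\Lambda)}+\|\partial_{z_1}^kh_\Lambda\|_{L^2(\W_\Lambda)}\leq C .
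\]
Extend $h_\Lambda$ by zero and take a weak limit $h$ in $L^2(V_{\mu'})$ along a sequence $\Lambda\to\infty$. On $V_\mu$, the function $h$ is holomorphic and $h,\partial_{z_1}^kh\in L^2(V_\mu)$. If $g\in L^2(V_{\mu'})$ is holomorphic, then $g\,w_\Lambda\mathbf 1_{\W_\Lambda}$ converges strongly to $g\,\omega\mathbf 1_{V_\mu}$, and so
\begin{equation}
\label{eq:ortho}
\int_{V_\mu}(f-h)\,\bar g\,\omega(t)\,dV=0 .
\end{equation}

\step{Step 2: Fourier analysis.} On $V_{\mu'}$, let $\zeta=x+iv$ be the branch of $\log z_1$ with $|v-t|<\pi/2$. Then $dV=\frac12|z_1|^2e^t\,dx\,dv\,dt\,d\arg z_2$. Let $H(\zeta)$ be the coefficient of $z_2^q$ in the Laurent expansion of $z_1h$ at fixed $\zeta$. It is holomorphic in the strip $|v|<\mu+\pi/2$. With $p(X):=(X-1)\cdots(X-k)$, we have
\[
\partial_{z_1}^k\big(z_1^{-1}H\big)=z_1^{-1}e^{-k\zeta}\,p(\partial_\zeta)H .
\]
So $H$ and $e^{-k\zeta}p(\partial_\zeta)H$ are square integrable on every smaller strip. By Cauchy's estimates, the functions $H$, $p(\partial_\zeta)H$ and $e^{-kx}p(\partial_\zeta)H$ belong to $L^2(\R)$. Write $\hat H(\xi):=\int_\R H(x)e^{-i\xi x}dx$. It follows that $p(i\xi)\hat H(\xi)$ is the $L^2$ boundary value of a function $\Psi$ holomorphic in $\{-k<\im\xi<0\}$.

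We now take $f=z_1^{-1}F(x,v,t)z_2^q$, with $F$ smooth and compactly supported in $\{|v-t|<\pi/2,\ |t|<\mu\}$. We apply \eqref{eq:ortho} to $g=z_1^{-1}e^{-(\zeta-x_0)^2}z_2^q$ for all $x_0\in\R$, and we use Plancherel's formula in $x$. The Fourier transform of $H(\cdot+iv)$ is $e^{-v\xi}\hat H(\xi)$, and that of a Gaussian does not vanish. We obtain
\[
\mathcal M(\xi)\hat H(\xi)=\Phi(\xi)\qquad\text{for almost every }\xi\in\R,
\]
where $\mathcal M$ and $\Phi$ are the entire functions
\begin{align*}
\mathcal M(\xi)&:=\int_{-\mu}^\mu\int_{t-\pi/2}^{t+\pi/2}e^{-2v\xi}e^{(q+1)t}\omega(t)\,dv\,dt=\frac{\sinh\pi\xi}{\xi}\,\hat\omega(q+1-2\xi),\\
\Phi(\xi)&:=\iiint F(x,v,t)\,e^{-i\xi x-v\xi}e^{(q+1)t}\omega(t)\,dx\,dv\,dt .
\end{align*}

\step{Step 3: Conclusion.} The holomorphic function $\mathcal M(\xi)\Psi(\xi)-p(i\xi)\Phi(\xi)$ has zero boundary values in $L^2_{\rm loc}(\R)$, so it vanishes on $\{-k<\im\xi<0\}$. At $\xi=\xi_0$, we have $\mathcal M(\xi_0)=0$, whereas $p(i\xi_0)\neq0$ because $i\xi_0$ is not real. Hence $\Phi(\xi_0)=0$ for every choice of $F$. This is false when $F\geq0$ is nonzero and supported close enough to a point.
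\end{proof}

\end{document}
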